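\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,microtype}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\ind}{\mathbf 1}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title[Riesz sets on algebraic surfaces]
{Riesz sets and $\Lambda(p)$ sets on algebraic surfaces}
\author{Claude}
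\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $E$ be the set of integer points of an algebraic set
$V\subset\C^d$ of dimension at most two. We prove that $E$ is small-2
if and only if it is Riesz, if and only if it is a $\Lambda(p)$ set
for every $p<3$, if and only if $V$ contains no rational line. The
$\Lambda(p)$ constant is then bounded in terms of $p$, $d$ and the
degree of $V$. More generally, the $\Lambda(p)$ constant of any set of
integer points of $V$ is comparable to the largest such constant on an
affine subspace contained in $V$. This is a discrete restriction
theorem with no $N^\epsilon$ loss and no hypothesis on curvature,
smoothness or coefficients. The proof uses martingales defined by
$2$-adic norms on the frequency lattice.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $\T^d=\R^d/\Z^d$, with normalized Haar measure $m$. For
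$E\subseteq\Z^d$, let $M_E(\T^d)$ be the space of measures whose
Fourier coefficients vanish off $E$. The set $E$ is \emph{Riesz} if
$M_E(\T^d)\subseteq L^1$, and \emph{small-$r$} if $\mu^{*r}\in L^1$
whenever $\mu\in M_E(\T^d)$. For $p>2$, let $K_p(E)$ be the least
constant such that
\begin{equation}\label{eq:lambda}
 \norm f_p\le K_p(E)\norm f_2
\end{equation}
for all trigonometric polynomials with spectrum in $E$. Following
Rudin \cite{Rudin}, we call $E$ a \emph{$\Lambda(p)$ set} if
$K_p(E)<\infty$. One has
\[
 \Lambda(p)\ \Longrightarrow\ \text{Riesz}\ \Longrightarrow\
 \text{small-2}.
\]
Neither implication can be reversed in general. For the first, the
example is the set of positive integers; for the second, examples were
recently constructed by Ohrysko \cite{Ohrysko}. Moreover, Tardivel
\cite{Tardivel} showed that the Riesz sets do not form a Borel family,
so that no simple criterion can describe them all. It is natural to
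look for a criterion among the spectra that arise in analysis. If $E$
is the set of integer zeros of a polynomial, then $M_E(\T^d)$ is the
space of measure solutions of a differential equation with constant
coefficients, and \eqref{eq:lambda} is a discrete restriction, or
periodic Strichartz, estimate without loss.

There is an evident obstruction. Call a line \emph{rational} if it
passes through two points of $\Z^d$. The integer points of such a line
form the spectrum of a singular idempotent measure. For curves there is
no other obstruction, by the fourth-moment argument used by Zygmund
\cite{Zygmund}. For surfaces that argument fails, since the paraboloid
in $\Z^3$ is not a $\Lambda(4)$ set; the problem for smaller exponents
goes back to Bourgain \cite{Bourgain}. Bourgain and Demeter \cite{BD}
obtained \eqref{eq:lambda} for positively curved surfaces and $p\le4$,
with a factor $N^\epsilon$ for frequencies of size $N$. Guth, Maldague
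and Oh \cite{GMO} proved an estimate with the same kind of loss for
polynomial graphs in $\R^3$ containing no segment. Jing and Wu
\cite{JW} showed, again up to an $\epsilon$ in the exponent, that lines
are the only source of large additive energy on an algebraic surface
in $\R^3$. Estimates with a loss do not exclude singular measures. The
recent preprint \cite{Lossless} removes the loss below the critical
exponent for positively curved hypersurfaces.

Our main result settles the question for all algebraic surfaces. The
\emph{degree} of an algebraic set is the sum of the degrees of its
irreducible components.

\begin{theorem}\label{thm:main}
Let $V\subset\C^d$ be an algebraic set of dimension at most two and
degree at most $D$, and let $E=V\cap\Z^d$. The following are
equivalent:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $V$ contains no rational line;
\item $E$ is small-$r$ for some $r\ge2$;
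\item $E$ is a Riesz set;
\item $E$ is a $\Lambda(p)$ set for every $2<p<3$.
\end{enumerate}
In that case $K_p(E)\le C(p,d,D)$, and every $\mu\in M_E(\T^d)$ has a
density of $L^p$ norm at most $C(p,d,D)\norm\mu$.
\end{theorem}

It follows from an inequality that also applies when lines are present.

\begin{theorem}[Reduction to affine subspaces]\label{thm:refined}
Let $V$ be as above and let $2<p<3$. For every $E\subseteq V\cap\Z^d$,
\begin{equation}\label{eq:refined}
 K_p(E)\le C(p,d,D)\sup_{L}K_p(E\cap L),
\end{equation}
where $L$ runs over the points, lines and planes contained in $V$.
\end{theorem}

The reverse inequality holds with constant one. The surface may be
singular, ruled or unbounded, and its curvature may vanish or change
sign. Applied to a graph, the theorem gives a lossless Strichartz
estimate for every integer polynomial dispersion relation on $\T^2$.

\begin{corollary}\label{cor:strichartz}
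Let $\omega\in\Z[n_1,n_2]$, and let $N_\omega$ be the union of the
rational lines on which $\omega$ is affine. For $2<p<3$,
\[
 \Bigl\lVert\sum_{n\in\Z^2\setminus N_\omega}
   a_ne^{2\pi i(n\cdot x+\omega(n)t)}\Bigr\rVert_{L^p(\T^3)}
 \le C(p,\deg\omega)\Bigl(\sum|a_n|^2\Bigr)^{1/2}.
\]
\end{corollary}

For instance, $N_\omega$ is empty for $n_1^3+2n_2^3$. It is the line
$n_1=0$ for the Zakharov--Kuznetsov symbol $n_1^3+n_1n_2^2$ and for
the negatively curved symbol $n_1^3-3n_1n_2^2$.

The paraboloid shows that both theorems fail at $p=4$. We do not
decide the range $3\le p<4$, or the case $\dim V\ge3$. For spheres and
elliptic paraboloids the range in \cite{Lossless} is larger than ours.
The contribution here is the removal of every geometric hypothesis
other than the necessary one.

The proof has no induction on scales. We suppose that the constant
$A=K_p(\Lambda)$ of a finite subset of $V$ is very large, and show that
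two pieces of a polynomial with separated normals cannot be large at
the same place. For three pieces with transverse normals this follows
from the Loomis--Whitney inequality. For two pieces $f,g$, we majorize
$|g|^{p-2}$ by a weight $\Psi$ whose spectrum lies in a prescribed
cone. The quadratic form $\int|f|^2\Psi$ then turns out to be almost
diagonal, provided that the direction common to the two tangent planes
is not asymptotic. Since a point has at most two asymptotic directions,
the remaining pairs contribute little. Separation and transversality
are measured $2$-adically throughout, so that frequency localizations
are conditional expectations.

Several ingredients are adapted from earlier work. Iterating the
Loomis--Whitney inequality is the approach of Guth \cite{Guth} and
Bejenaru \cite{Bejenaru} to the multilinear estimates of Bennett,
Carbery and Tao \cite{BCT}. The passage from multilinear to linear
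estimates follows Bourgain and Guth \cite{BG}. Asymptotic directions
are central in \cite{GMO}, and non-archimedean localization was used
for the parabola in \cite{GLY}.

\medskip
\noindent\textbf{Organization of the paper.}\par\nobreak
\noindent
Section~\ref{sec:prelim} contains the martingale and combinatorial
tools. Section~\ref{sec:geometry} states the central estimate,
Theorem~\ref{thm:core}, and compares secants of a surface with its
tangents. Section~\ref{sec:weighted} proves the bilinear bound away
from asymptotic directions. Section~\ref{sec:pairs} removes that
restriction and proves Theorem~\ref{thm:core}. The results stated above
are deduced in Section~\ref{sec:algebra}.

\subsection*{Notation and conventions}
We fix $2<p<3$ and put $q=p/2$ and $q'=q/(q-1)$. Constants $C$ depend
only on $p$, $d$ and $D$, unless a subscript indicates otherwise.
Integrals are taken with respect to $m$. For a trigonometric
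polynomial $f$ and a set $S$ of frequencies, $f_S$ is the part of $f$
with spectrum in $S$, and $w_f(S)=\norm{f_S}_2^2$ is the \emph{weight}
of $S$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:union}
 K_p\Bigl(\bigcup_iS_i\Bigr)^2\le\sum_iK_p(S_i)^2.
\end{equation}
On $\Q_2$ and its algebraic closure $\overline\Q_2$, the symbol
$|\cdot|$ denotes the $2$-adic absolute value, so $|2|=1/2$. It always
has this meaning when applied to frequencies or to geometric quantities
derived from them.

\section{Martingale and combinatorial preliminaries}\label{sec:prelim}
Nothing in this section involves a surface.

\subsection{Frames and flat functions}
A \emph{frame} is a basis $(x,y,z)$ of the linear forms on $\Q_2^3$.
It defines the norm $|h|=\max(|x(h)|,|y(h)|,|z(h)|)$. The \emph{size}
of a form $ax+by+cz$ is $\max(|a|,|b|,|c|)$. A nonzero form can be
scaled to have size one, and its coefficients modulo two then give its
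\emph{reduction} in $\F_2^3\setminus\{0\}$, which does not depend on
the scaling. If $\ell$ has size one and reduction $\nu$, the cone
\[
 \cC_\nu=\{0\}\cup\{h\in\Z^3:|\ell(h)|<|h|\}
\]
depends only on the frame and on $\nu$. A function on $\T^3$ is
\emph{$\nu$-flat} if its spectrum lies in $\cC_\nu$. We also write
$x,y,z$ for the reductions of these three forms. Two frames are
\emph{equivalent} if they differ by a scalar multiple of a matrix in
$GL_3(\Z_2)$. Such a change relabels the reductions linearly and
preserves the cones.

Given a frame, let $\Gamma_j=\{h\in\Z^3:|h|\le2^j\}$ for $j\in\Z$.
This subgroup has finite index. The Fourier projection $\E_j$ onto
$\Gamma_j$ is averaging over its annihilator, and so is a conditional
expectation. It is the identity for large $j$, and $\E_jF\to\int F$
in $L^1$ as $j\to-\infty$. Put
\[
 \Delta_j=\E_j-\E_{j-1},\qquad F^*=\sup_j|\E_jF|,\qquad
 \cS F=\Bigl(\sum_j|\Delta_jF|^2\Bigr)^{1/2}.
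\]
Write the frame as $(\ell_1,\ell_2,\ell_3)$. The map
$h\mapsto(-1)^{2^j\ell_i(h)}$ is a character of $\Gamma_j$, and extends
to a character of $\Z^3$, that is, to a point $a_i\in\T^3$. Comparison
of Fourier coefficients gives
\begin{equation}\label{eq:cube}
 \E_{j-1}F(\theta)=\frac18\sum_{\omega\in\{0,1\}^3}
   \E_jF(\theta+\omega_1a_1+\omega_2a_2+\omega_3a_3).
\end{equation}
In particular, $\E_jF\le8\E_{j-1}F$ when $F\ge0$.

\begin{lemma}\label{lem:LW}
Let $\rho_1,\rho_2,\rho_3\ge0$ be bounded. Suppose that, in one frame,
$\rho_i$ is $\nu_i$-flat and $\nu_1,\nu_2,\nu_3$ are linearly
independent. Then
\[
 \int(\rho_1\rho_2\rho_3)^{1/2}\le\prod_i\Bigl(\int\rho_i\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
After an equivalent change of frame, $\nu_i$ is the reduction of
$\ell_i$. Each frequency of $\E_j\rho_i$ satisfies $|\ell_i(h)|<2^j$,
so $\E_j\rho_i$ is invariant under translation by $a_i$. The
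Loomis--Whitney inequality on $\{0,1\}^3$ and \eqref{eq:cube} give
\[
 \E_{j-1}\prod_i(\E_j\rho_i)^{1/2}\le\prod_i(\E_{j-1}\rho_i)^{1/2}.
\]
Integrate, iterate, and let $j\to-\infty$.
\end{proof}

A fractional power of a flat function is not flat, but it has a good
flat majorant.

\begin{lemma}[Flat powers]\label{lem:power}
Let $\rho\ge0$ be a $\nu$-flat trigonometric polynomial with
$\int\rho=1$, and let $0<\gamma<1$. There is a bounded $\nu$-flat
function $\Psi$, with only finitely many nonzero differences
$\Delta_j\Psi$, such that
\[
 \tfrac12(\rho^*)^\gamma\le\Psi\le\Psi^*\le C_\gamma(\rho^*)^\gamma,
 \qquad \int\Psi\le C_\gamma.
\]
\end{lemma}
\begin{proof}
For $k\ge0$, stop the martingale of $\rho$ when it first exceeds $2^k$:
\[
 \rho^{(k)}=1+\sum_j
   \ind_{\{\sup_{i<j}\E_i\rho\le2^k\}}\Delta_j\rho.
\]
The indicator has spectrum in $\Gamma_{j-1}$. If $h\in\cC_\nu$ and
$|h|=2^j$, then $h+\Gamma_{j-1}\subset\cC_\nu$. Hence $\rho^{(k)}$ is
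$\nu$-flat. It is nonnegative, has integral one, exceeds $2^k$ where
$\rho^*>2^k$, and has maximal function at most
$\min(2^{k+3},\rho^*)$. Since $\rho^*\ge1$, the function
$\Psi=1+\sum_{k\ge0}2^{k(\gamma-1)}\rho^{(k)}$ has the required
properties.
\end{proof}

The next lemma is a standard use of good-$\lambda$ inequalities
\cite{Burkholder}.

\begin{lemma}\label{lem:goodlambda}
Let $\Psi\ge0$ be bounded, with finitely many nonzero differences. For
$L\ge4$,
\[
 \norm{\cS\Psi\cdot\ind_{\{\cS\Psi>L\Psi^*\}}}_{q'}
 \le CL^{-2/q'}\norm\Psi_{q'}.
\]
\end{lemma}
\begin{proof}
Put $\delta=4/L$. Let $\sigma$ be the first time the partial square
function exceeds $\lambda$, and $\tau$ the first time $\E_j\Psi$
exceeds $\delta\lambda$. The sum $\sum_{\sigma<j\le\tau}|\Delta_j\Psi|^2$
is at least $2\lambda^2$ on $\{\cS\Psi>2\lambda,\ \Psi^*\le\delta\lambda\}$.
By orthogonality and \eqref{eq:cube}, its integral is at most
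$(8\delta\lambda)^2m(\cS\Psi>\lambda)$. Thus
\[
 m(2\lambda<\cS\Psi\le4\lambda,\ \cS\Psi>L\Psi^*)
 \le32\delta^2m(\cS\Psi>\lambda).
\]
Multiply by $\lambda^{q'}$, sum over $\lambda\in2^\Z$, and use
Burkholder's inequality $\norm{\cS\Psi}_{q'}\le C\norm\Psi_{q'}$.
\end{proof}

\subsection{Partitions into cells}
We shall repeatedly use the following \emph{grouping principle}. A
finite list of nonnegative numbers with sum at most two can be cut into
$O_\delta(1)$ consecutive blocks, each of which is a single term or
has sum at most $\delta$.

A \emph{ball} is a set $B=a+2^k\Z_2^2\subseteq\Z_2^2$. It has four
\emph{children} of half its radius. Let
$\overline B\subset\overline\Q_2^{\,2}$ be the closed ball with the same
centre and radius; disjoint balls have disjoint extensions. An
\emph{annulus} is a difference $B\setminus B'$ of balls
$B'\subsetneq B$, and is a \emph{shell} if $B'$ is a child of $B$. A
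\emph{cell} is a ball or an annulus. Given two disjoint cells, some
ball contains one of them and misses the other. For a measure $\mu$ on
$\overline\Q_2^{\,2}$, the \emph{mass} of a cell is $\mu(\overline B)$
or $\mu(\overline B\setminus\overline{B'})$, respectively. The
following is a version of the box decomposition of \cite{Arya}.

\begin{lemma}\label{lem:cells}
Let $\mu$ be a finitely supported positive measure on
$\overline\Q_2^{\,2}$ of total mass at most two, whose atoms have mass
at most $\delta$. Then $\Z_2^2$ has a partition into $O_\delta(1)$
cells of mass at most $\delta$.
\end{lemma}
\begin{proof}
Call a ball heavy if its mass exceeds $\delta$; we may assume that
$\Z_2^2$ is heavy. The heavy balls form a finite tree with at most
$2/\delta$ leaves. Hence at most $4/\delta$ of them are leaves or
branch points. Take the children of these that are not heavy as cells.
What remains is a union of at most $4/\delta$ annuli, each made of
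consecutive shells $B\setminus B'$ in which $B'$ is the only heavy child
of $B$. Apply the grouping principle to each annulus. Every block is an
annulus of mass at most $\delta$, or a single shell, which is the union
of three balls that are not heavy.
\end{proof}

\subsection{A balanced frame}
We also need a $2$-adic substitute for Forster's isotropic position
\cite{Forster}.

\begin{lemma}\label{lem:frame}
Let $\mu$ be a finitely supported probability measure on the nonzero
linear forms on $\Q_2^3$, giving mass less than $1/2$ to every
two-dimensional subspace. In some frame, three independent reductions
each have mass at least $1/40$.
\end{lemma}
\begin{proof}
Suppose not. In every frame there is then a plane in $\F_2^3$ whose
complement has mass less than $1/10$. Pass to an equivalent frame,
keeping all sizes, in which this plane is spanned by $y$ and $z$, and
replace $x$ by $2x$. This doubles the size of the forms whose reduction
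is outside the plane and keeps the other sizes. It doubles the absolute
value of the determinant of any three forms.

Repeat this step $J$ times. The mean number of doublings of a form is
at most $J/10$. So the forms doubled at most $J/5$ times have mass at
least $1/2$, and include three independent forms. A determinant is
bounded by the product of the three sizes. Therefore
$2^J\le C_\mu2^{3J/5}$, which is false for large $J$.
\end{proof}

\section{Secants and tangents}\label{sec:geometry}
Let $P$ be a rational polynomial in three variables of degree at most
$D$. Let $\Lambda\subset\Z^3$ be a finite nonempty set of zeros of $P$.
We assume that at each $\xi\in\Lambda$ the \emph{normal} $dP_\xi$ is
nonzero, and that the Hessian of $P$ is not identically zero on the
tangent plane $\ker dP_\xi$. There are then at most two tangent
directions over $\overline\Q_2$ on which the Hessian form vanishes.
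These are the \emph{asymptotic directions} at $\xi$.

Call $S\subseteq\Lambda$ \emph{polar} if its normals span a space of
dimension at most two. Equivalently, some nonzero vector over
$\overline\Q_2$ is tangent at every point of $S$. Since the normals are
rational, this vector can be taken rational.
Sections~\ref{sec:geometry}--\ref{sec:pairs} prove the following.

\begin{theorem}[Reduction to polar sets]\label{thm:core}
Put $A=K_p(\Lambda)$ and $A_0=\max\{K_p(S):S\text{ polar}\}$. Then
$A\le CA_0$.
\end{theorem}

\subsection{Tangent vectors that imitate a secant}
Fix a frame and express $P$ in it. Near a zero with $P_z\ne0$, the
surface is a graph $z=z(x,y)$ over $\Q_2$. Write $u=z_x$ and $s=z_y$,
so that the normal is proportional to
\[
 z-ux-sy.
\]
Let $W\subset\Q_2^5$ be the set of the resulting points $(x,y,z,u,s)$.
We identify a zero with $P_z\ne0$ with its image in $W$. The tangent
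vectors $v$ of $W$ are defined by
\begin{equation}\label{eq:tangent}
 v_z=uv_x+sv_y,\qquad v_u=z_{xx}v_x+z_{xy}v_y,\qquad
 v_s=z_{xy}v_x+z_{yy}v_y.
\end{equation}

We need two standard properties of semialgebraic sets over $\Q_2$, that
is, sets definable in the field $\Q_2$. The relation $|a|\le|b|$ is
semialgebraic. Part (a) is van den Dries's theorem on definable Skolem
functions \cite{vdD}. Part (b) is Denef's cell decomposition
\cite{Denef}, in its analytic form \cite{SvdD,Cluckers}, applied to a
function, its derivative and its fibres.

\begin{fact}\label{fact:semi}
\textup{(a)} Every semialgebraic surjection has a semialgebraic section.

\textup{(b)} Let $g_b:X_b\to\Q_2$, $X_b\subseteq\Q_2$, be a
semialgebraic family of functions. There is an integer $N$ such that,
for each $b$, every fibre of $g_b$ has at most $N$ isolated points, and
there is a set $Z_b\subset\Q_2$ of at most $N$ points, containing $0$,
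with the following property. If $t\in X_b\setminus Z_b$, then the disc
with centre $t$ and radius $2^{-N}\operatorname{dist}(t,Z_b)$ lies in
$X_b$, and on it $g_b$ is locally analytic and $|g_b|$ and $|g_b'|$ are
constant.
\end{fact}

In (b), suppose that $|t|\ne|c|$ for all $c\in Z_b$. The disc then has
radius $2^{-N}|t|$. If $g_b'(t)\ne0$, the function takes each value at
most $N$ times on this disc, and maps it into
$\{|\cdot|\le|g_b(t)|\}$. The change of variables formula for Haar
measure gives
\begin{equation}\label{eq:logder}
 |tg_b'(t)|\le N2^N|g_b(t)|.
\end{equation}

\begin{lemma}\label{lem:tangent}
There is a power of two $N_0$, depending only on $D$, with the
following property in every frame. To each $\xi\in W$ one can assign a
set $R(\xi)\subset2^\Z$ of $N_0$ elements so that, if $\eta\in W$ and
$i$ is a coordinate with $|\eta_i-\xi_i|\notin R(\xi)\cup\{0\}$, then
some tangent vector $v$ at $\eta$ satisfies
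\begin{equation}\label{eq:imitate}
 v_i=\eta_i-\xi_i,\qquad
 |v_j|\le N_0|\eta_j-\xi_j|\quad\text{for all five coordinates }j.
\end{equation}
\end{lemma}
\begin{proof}
Fix $i$. For $c\in\Q_2$, let $Y$ be the set of $\eta\in W$ with
$\eta_i\ne\xi_i$ at which no tangent vector satisfies
\eqref{eq:imitate} with $|c|$ in place of $N_0$. Put
$X=\{\eta_i-\xi_i:\eta\in Y\}$. These are semialgebraic families, whose
parameters are $c$, $\xi$ and the coefficients of $P$ in the frame. By
Fact~\ref{fact:semi}(a) there is a semialgebraic family of maps
$g:X\to Y-\xi$ with $g_i(t)=t$. Apply (b) to their five coordinates.
The integer $N$ depends only on $D$, and in particular not on $c$.

Choose a power of two $N_0\ge25N2^N$, and take $|c|=N_0$. If $t\in X$
and $|t|$ avoids a certain set of at most $5N$ values, then by
\eqref{eq:logder} the tangent vector $v=tg'(t)$ satisfies
\eqref{eq:imitate} at $\xi+g(t)\in Y$. This is impossible, so $|t|$
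takes at most $5N$ values on $X$. Collect these values for all five
$i$, and enlarge the set to $N_0$ elements.
\end{proof}

From now on, $\eps=1/(2N_0^2)$.

\subsection{A random selection}
For $\xi,\eta\in W$, write $\Delta x=\eta_x-\xi_x$, and similarly for
the other coordinates. The symbol $|\xi-\eta|$ still denotes
$\max(|\Delta x|,|\Delta y|,|\Delta z|)$. Call $\{\xi,\eta\}$ an
\emph{edge} if
\[
 |\Delta y|\le|\Delta x|\ne0,\qquad|\Delta u|\le|\Delta s|\ne0.
\]
Under condition \eqref{eq:curved} below, no tangent vector has this
shape. Secants may have it, but only at a few scales. We say that
$Y\subseteq\Lambda\cap W$ has \emph{depth at most $k$} if
$Y-Y\subset\cC_z$ and there are sets $R'(\xi)$ of at most $k$ elements
such that, for every edge in $Y$, the number $|\xi-\eta|$ lies in
exactly one of $R'(\xi)$ and $R'(\eta)$. This property passes to
subsets.

\begin{lemma}\label{lem:select}
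Suppose that $|u|,|s|\le\eps$ on $S\subseteq\Lambda\cap W$. There is a
random subset $Y\subseteq S$, containing each point with probability
$8^{-N_0}$, such that $Y-Y\subset\cC_z$. If also
\begin{equation}\label{eq:curved}
 z_{xx}\ne0,\qquad|z_{xy}|,|z_{yy}|\le\eps|z_{xx}|\quad\text{on }S,
\end{equation}
then $Y$ has depth at most $N_0$.
\end{lemma}
The first assertion is a variant of the piecewise Lipschitz theorem of
Cluckers, Comte and Loeser \cite{CCL}.
\begin{proof}
For each $i\in\{x,z,s\}$ and $r\in2^\Z$, choose an independent fair
bit. Keep $\xi$ if, for all three $i$ and all $r\in R(\xi)$, that bit
equals the binary digit of $\xi_i$ in the place of absolute value $r$.
Two numbers at distance $r$ differ in that digit. Hence
\begin{equation}\label{eq:notboth}
 |\eta_i-\xi_i|\notin R(\xi)\cap R(\eta)
 \qquad(\xi,\eta\in Y,\ i\in\{x,z,s\}).
\end{equation}

Suppose that $\xi,\eta\in Y$ and $|\Delta z|=|\xi-\eta|\ne0$. By
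\eqref{eq:notboth} and symmetry, we may assume that
$|\Delta z|\notin R(\xi)$. Lemma~\ref{lem:tangent} and the first
equation in \eqref{eq:tangent} give $|\Delta z|\le\eps N_0|\Delta z|$,
a contradiction. Thus $Y-Y\subset\cC_z$.

Assume \eqref{eq:curved}, let $\{\xi,\eta\}$ be an edge in $Y$, and
suppose that neither $|\Delta x|$ nor $|\Delta s|$ lies in $R(\xi)$.
Put $\kappa=|z_{xx}(\eta)|$. Lemma~\ref{lem:tangent} with $i=x$, and
then with $i=s$, gives by \eqref{eq:tangent}
\[
 \kappa|\Delta x|\le N_0|\Delta u|\le N_0|\Delta s|,\qquad
 |\Delta s|\le\eps\kappa N_0|\Delta x|.
\]
This contradicts $\eps N_0^2<1$. So each of $R(\xi)$ and $R(\eta)$
contains $|\Delta x|$ or $|\Delta s|$. By \eqref{eq:notboth}, exactly
one of them contains $|\Delta x|=|\xi-\eta|$.
\end{proof}

\subsection{Flat majorants and transverse triples}
A \emph{residue set} is the set of points of $\Lambda$ whose normal has
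a given reduction in a given frame. Three subsets of $\Lambda$ are
\emph{transverse} if there is a frame in which any three normals, one
from each set, have independent reductions.

\begin{lemma}\label{lem:majorant}
\textup{(i)} Let $f$ have spectrum in the residue set with reduction
$\nu$. There is a $\nu$-flat trigonometric polynomial $\rho\ge|f|^2$
with
\[
 \int\rho\le C\norm f_2^2,\qquad\norm\rho_q\le CA^2\norm f_2^2.
\]
\textup{(ii)} Let $S_1,S_2,S_3$ be transverse, and let $\sigma_i$ be a
finite sum of functions $|f|^2$, with each $f$ having spectrum in
$S_i$. If $\int\sigma_i\le1$ for each $i$, then
\begin{equation}\label{eq:trilinear}
 \int(\sigma_1\sigma_2\sigma_3)^{1/2}\le C,\qquad
 \norm{\min(\sigma_1,\sigma_2,\sigma_3)}_q\le C.
\end{equation}
\end{lemma}
\begin{proof}
Split the residue set into at most $\eps^{-3}$ parts, on each of which
the normals, scaled to size one, lie within $\eps$ of one form. It is
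enough to treat one part. In an equivalent frame that form is $z$, and
$|u|,|s|\le\eps$. With $Y$ as in Lemma~\ref{lem:select},
$f=8^{N_0}\E_Yf_Y$. So $\rho=64^{N_0}\E_Y|f_Y|^2$ satisfies (i). For
(ii), split each $S_i$ according to the reduction, and apply (i) and
Lemma~\ref{lem:LW}. The second inequality follows from the first,
since $q<3/2$.
\end{proof}

\section{A bilinear estimate away from asymptotic directions}
\label{sec:weighted}
Suppose that Theorem~\ref{thm:core} is false. Then there is a sequence
of pairs $(P,\Lambda)$, with $D$ fixed, along which $A/A_0\to\infty$.
Since $A_0\ge1$, also $A\to\infty$.

In this section and the next, every set, function and frame may depend
on the term of this sequence. The word \emph{bounded}, applied to a
number of sets, and the symbols $O$ and $o$ refer to the sequence.
Auxiliary parameters such as $\delta$, $L$ and $k$ are fixed before the
limit is taken. A polynomial $f$ is \emph{admissible} if its spectrum
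lies in $\Lambda$ and $\norm f_2\le1$. We constantly use
\begin{equation}\label{eq:basic}
 \norm{f_S}_p^p\le A^pw_f(S)^q.
\end{equation}

\begin{proposition}\label{prop:bilinear}
In some frame, suppose that $|u|,|s|\le\eps$ and \eqref{eq:curved} hold
on $S$, and that the normals of $T$ reduce to $y$. If $f$ and $g$ are
admissible, with spectra in $S$ and $T$, then
$\norm{\min(|f|,|g|)}_p=o(A)$.
\end{proposition}

\subsection{Diffuse polynomials and small square functions}
An admissible $f$ is \emph{diffuse} if the largest weight of a polar
set is $o(1)$. Given any admissible $f$, remove polar sets of weight
greater than $A_0/A$ from its spectrum, one after another. At most
$A/A_0$ sets are removed. By \eqref{eq:union}, the removed part has
$L^p$ norm at most $(AA_0)^{1/2}$. Thus
\begin{equation}\label{eq:diffuse}
 \text{for some $S$, the polynomial $f_S$ is diffuse and }
 \norm{f-f_S}_p=o(A).
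\end{equation}

\begin{lemma}\label{lem:square}
There is $\vartheta=\vartheta(p)<1$ with the following property. For
every diffuse $f$ and every $k\ge0$, boundedly many residue sets
generate a Boolean algebra containing a partition $\mathcal P$ of
$\Lambda$ with
\[
 \Bigl\lVert\sum_{G\in\mathcal P}|f_G|^2\Bigr\rVert_q
 \le\vartheta^kA^2\norm f_2^2+o(A^2).
\]
\end{lemma}
\begin{proof}
The case $k=0$ is trivial. Assume the statement for $k$, and put
$w=\norm f_2^2$. For those terms of the sequence in which a polar set
has weight at least $w/2$, we have $w=o(1)$, and the trivial partition
suffices. For the other terms, Lemma~\ref{lem:frame} gives transverse
residue sets $S_1,S_2,S_3$ of weights $w_i\ge w/40$. Let $S_4$ be the
rest of $\Lambda$, with weight $w_4$. The inductive hypothesis for each
$f_{S_i}$ gives a partition of $S_i$ whose sum of squares $\sigma_i$
has $L^q$ norm at most $\vartheta^kA^2w_i+o(A^2)$.

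For $i\le3$, put $\sigma_i'=w\sigma_i/(40w_i)\le\sigma_i$. Pointwise,
\[
 \sum_{i\le3}\sigma_i'\le\min_{i\le3}\sigma_i
   +2^{1/q'}\Bigl(\sum_{i\le3}(\sigma_i')^q\Bigr)^{1/q}.
\]
By \eqref{eq:trilinear}, the left side has norm at most
$2^{1/q'}3^{1/q}\vartheta^kA^2w/40+o(A^2)$. By the triangle inequality,
the rest of $\sum_{i\le4}\sigma_i$ has norm at most
$37\vartheta^kA^2w/40+o(A^2)$. So we may take
$\vartheta=(37+2^{1/q'}3^{1/q})/40<1$.
\end{proof}

\subsection{The weight}
We begin the proof of Proposition~\ref{prop:bilinear}. Add one to the
majorant of $|g|^2$ from Lemma~\ref{lem:majorant}(i), and normalize its
integral. Apply Lemma~\ref{lem:power} with $\gamma=q-1$, and again with
$\gamma=2(q-1)=p-2<1$. Together with Doob's maximal inequality, this
gives $y$-flat functions $\Psi,\widetilde\Psi\ge0$ such that
\begin{equation}\label{eq:weight}
 |g|^{p-2}\le C\Psi,\quad \Psi^*\le C\Psi,\quad
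 \norm\Psi_{q'}\le CA^{p-2},\quad
 \Psi^2\le C\widetilde\Psi,\quad\int\widetilde\Psi\le C.
\end{equation}
Define the positive semidefinite form
\[
 \langle f_1,f_2\rangle=A^{-p}\int f_1\overline{f_2}\,\Psi.
\]
H\"older's inequality gives, for any function $F$,
\begin{equation}\label{eq:holder}
 A^{-p}\int|F|\Psi\le CA^{-2}\norm F_q.
\end{equation}
Since $\min(|f|,|g|)^p\le C|f|^2\Psi$, we must prove that
$\langle f,f\rangle=o(1)$.

Let $b_k$ be the maximum of $\langle f,f\rangle$ over admissible $f$
whose spectrum lies in $S$ and has depth at most $k$. By
Lemma~\ref{lem:select} and the identity $f=8^{N_0}\E_Yf_Y$, it suffices
to show that $b_{N_0}=o(1)$. We prove $b_k=o(1)$ by induction on
$k\ge0$. Fix $f$ attaining $b_k$. By \eqref{eq:diffuse} and
\eqref{eq:holder}, we may replace it by a diffuse $f$ with
$\langle f,f\rangle=b_k+o(1)$.

Call $X\subseteq S$ a \emph{cut} if $\langle f_Y,f_{Y'}\rangle=o(1)$
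uniformly for $Y\subseteq X$ and $Y'\subseteq S\setminus X$. A Boolean
combination of boundedly many cuts is a cut. A subset of the
$(u,s)$-plane will be identified with its preimage in $S$. We shall
show that all residue sets are cuts.

\subsection{Balls are cuts}
Let $B$ be a ball with centre $(u_0,s_0)$ and radius $|t|\le1$. Let
$Y\subseteq B$ and $Y'\cap B=\varnothing$. By splitting $Y'$, we reduce
to two cases.

\smallskip
\emph{Case 1: $|u-u_0|>|s-s_0|$ on $Y'$.} Use the frame $(x,y,z')$,
where $z'=(z-u_0x-s_0y)/t$. The normals are proportional to
\begin{equation}\label{eq:ballframe}
 z'-\frac{u-u_0}t\,x-\frac{s-s_0}t\,y.
\end{equation}
On $Y$ their reductions have a nonzero $z'$-coefficient, and on $Y'$
they reduce to $x$. The new norm is at least the old one, because
$z=tz'+u_0x+s_0y$. So $\widetilde\Psi$ is $y$-flat in the new frame too.
Split $Y$ by reduction, and apply Lemmas~\ref{lem:majorant}(i)
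and~\ref{lem:LW}:
\[
 \int|f_Yf_{Y'}|\Psi\le C\int|f_Yf_{Y'}|\widetilde\Psi^{1/2}
 \le C=o(A^p).
\]

\smallskip
\emph{Case 2: $|u-u_0|\le|s-s_0|$ on $Y'$.} We return to the original
frame and expand:
\begin{equation}\label{eq:expand}
 \int f_Y\overline{f_{Y'}}\,\Psi
 =\sum_{\xi\in Y,\ \eta\in Y'}
   \widehat f(\xi)\overline{\widehat f(\eta)}\,\widehat\Psi(\eta-\xi).
\end{equation}
Every pair here satisfies $|\Delta u|\le|\Delta s|\ne0$. In a nonzero
term, $\eta-\xi\in\cC_y\cap\cC_z$, so $|\Delta y|<|\Delta x|$. Thus
only edges contribute. If $k=0$ there are none. If $k\ge1$, each
nonzero term has $|\xi-\eta|$ in exactly one of $R'(\xi)$ and
$R'(\eta)$. We estimate the terms of the first kind; the others are
treated by interchanging $Y$ and $Y'$.

Let $f_j$ be the part of $f_Y$ with frequencies $\xi$ such that
$2^j\in R'(\xi)$. The terms of the first kind add up to
\begin{equation}\label{eq:para}
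 \sum_j\int f_j\overline{f_{Y'}}\,\Delta_j\Psi.
\end{equation}
The spectrum of $f_j$ contains no edge of length $2^j$. Deleting $2^j$
from the sets $R'$ therefore shows that it has depth at most $k-1$.
Also $\sum_j\norm{f_j}_2^2\le k$. Hence $F=(\sum_j|f_j|^2)^{1/2}$
satisfies
\[
 \norm F_p^2\le kA^2,\qquad\int F^2\Psi\le kb_{k-1}A^p.
\]
The modulus of \eqref{eq:para} is at most $\int F|f_{Y'}|\cS\Psi$.
Split this integral according to whether $\cS\Psi\le L\Psi^*$. By
\eqref{eq:weight}, \eqref{eq:holder} and Lemma~\ref{lem:goodlambda},
it is at most
\begin{multline*}
 CL\Bigl(\int F^2\Psi\Bigr)^{1/2}\Bigl(\int|f_{Y'}|^2\Psi\Bigr)^{1/2}
 +CL^{-2/q'}\norm F_p\norm{f_{Y'}}_p\norm\Psi_{q'}\\
 \le C\sqrt k\,\bigl(Lb_{k-1}^{1/2}+L^{-2/q'}\bigr)A^p.
\end{multline*}
Since $b_{k-1}=o(1)$ and $L$ is arbitrary, $B$ is a cut.

\subsection{Residue sets are cuts}
In any frame, the three coefficients of $z-ux-sy$ form a basis of the
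affine functions of $(u,s)$, and every basis arises in this way. A
primitive vector in a $\Z_2$-lattice extends to a basis of the lattice.
So, after an equivalent change of frame, the coefficients are
$(1,v_1,v_2)$, where $v_1,v_2$ are affine coordinates. If
$|v_1|,|v_2|\le1$, the reduction is determined by $v_1$ and $v_2$
modulo two. Otherwise it is determined by comparing $|v_1|$ with
$|v_2|$. A residue set is therefore a Boolean combination of boundedly
many \emph{strips} $\{|v|\le r\}$, with $v$ affine and nonconstant, and
\emph{sectors} $\{|v_1|<|v_2|\}$.

We use the following test. Let $X\subseteq S$. Suppose that for every
$\delta>0$ there is a partition of $S$ into boundedly many cuts $G$
with these properties:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $G\cap X$ is a cut, except for the members of a subfamily
$\mathcal G$, each of which has weight at most $\delta$;
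\item for distinct $G,G'\in\mathcal G$, three of the sets $G\cap X$,
$G\setminus X$, $G'\cap X$, $G'\setminus X$ are transverse.
\end{enumerate}
Then $X$ is a cut. Indeed, for $Y\subseteq X$ and
$Y'\subseteq S\setminus X$, put $F_G=|f_{Y\cap G}f_{Y'\cap G}|$. By (a)
and \eqref{eq:holder},
\[
 |\langle f_Y,f_{Y'}\rangle|
 \le CA^{-2}\Bigl\lVert\sum_{G\in\mathcal G}F_G\Bigr\rVert_q+o(1),
 \qquad
 \sum_GF_G\le\max_GF_G+\sum_{G\ne G'}(F_GF_{G'})^{1/2}.
\]
By \eqref{eq:basic}, $\norm{\max_GF_G}_q^q\le\delta^{q-1}A^p$. By (b),
$F_GF_{G'}=|f_1f_2f_3f_4|$, where all factors are admissible and the
first three have transverse spectra. Hence \eqref{eq:trilinear} gives
\[
 \int(F_GF_{G'})^{q/2}
 \le\Bigl(\int|f_1f_2f_3|^{p/3}\Bigr)^{3/4}\norm{f_4}_p^{p/4}
 \le CA^{p/4}=o(A^p).
\]
Letting $\delta\to0$ proves the test.

\smallskip
\emph{Strips.} Let $X=\{|v|\le r_0\}$, where the linear part of $v$ has
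norm one and $r_0\in2^\Z$. The fibres of $(u,s)$ are polar, so
Lemma~\ref{lem:cells} applies to the image of $w_f$. The resulting cells
are cuts. Let $\mathcal G$ consist of those meeting both $X$ and its
complement. Given two of them, some ball $B$ contains one, say $G$, and
misses the other, $G'$. Since $B$ meets $X$ and its complement, its
radius $r$ exceeds $r_0$, and $B=\{|v|\le r,\ |v'|\le r\}$ for a
suitable second coordinate $v'$. Choose multiples $v_1,v_2$ of $v,v'$
with $|v_1|=|v|/r_0$ and $|v_2|=|v'|/r$. The reduction of $(1,v_1,v_2)$
is
\[
 (1,*,*)\text{ on }G\cap X,\qquad(0,1,0)\text{ on }G\setminus X,\qquad
 (0,0,1)\text{ on }G'\cap X.
\]
So (b) holds, and strips are cuts.

\smallskip
\emph{Sectors.} Let $X=\{|v_1|<|v_2|\}$ and $M=\max(|v_1|,|v_2|)$. Each
set $\{M\le r\}$ is an intersection of two strips, and so is a cut.
Apply the grouping principle to the weights of the finitely many level
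sets of $M$ in $S$, in increasing order. This partitions $S$ into cuts.
If $G$ is a single level set, then $G\cap X$ is empty or is the
intersection of $G$ with a strip. The other blocks have weight at most
$\delta$ and form $\mathcal G$. Given two of them, we can scale $v_1$
and $v_2$ by a common factor so that $M\le1$ on one, say $G$, and $M>1$
on the other, $G'$. The reduction is then
\[
 (1,*,*)\text{ on }G,\qquad(0,1,*)\text{ on }G'\setminus X,\qquad
 (0,0,1)\text{ on }G'\cap X.
\]
So sectors are cuts as well.

\smallskip
It follows that the partitions of Lemma~\ref{lem:square}, restricted to
$S$, consist of cuts. For every fixed $n$, that lemma and
\eqref{eq:holder} give
\[
 \langle f,f\rangle=\sum_{G\in\mathcal P}\langle f_G,f_G\rangle+o(1)
 \le C\vartheta^n+o(1).
\]
Thus $b_k=o(1)$. This completes the induction and the proof of
Proposition~\ref{prop:bilinear}.

\section{Pairs with separated normals}\label{sec:pairs}
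We keep the sequence fixed in Section~\ref{sec:weighted}, and now
remove the hypothesis \eqref{eq:curved}.

\begin{proposition}\label{prop:pairs}
Let $f,g$ be admissible, with spectra $S,T$. Suppose that in some frame
no normal of $S$ has the same reduction as a normal of $T$. Then
$\Phi=\min(|f|,|g|)$ satisfies $\norm\Phi_p=o(A)$.
\end{proposition}

The minimum is subadditive in each argument, so we may split $S$ and
$T$ into boundedly many parts. After doing so and passing to an
equivalent frame, we may assume that their normals are proportional to
\[
 z-ux-sy\quad\text{and}\quad y-u'x-s'z,\qquad
 |u|,|s|,|u'|,|s'|\le\eps.
\]
By \eqref{eq:diffuse}, we may also assume that $f$ is diffuse.

\subsection{The plane of directions}
Represent the direction $(x,y,z)=(1,\beta,\alpha)$ by the point
$(\beta,\alpha)$. The tangent directions at $\xi\in S$ form the line
$\alpha=u+s\beta$, and those at $\eta\in T$ form the line
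$\beta=u'+s'\alpha$. These lines meet in one point, which lies in
$\Z_2^2$. For a ball $B$ in this plane, let $S_B$ and $T_B$ be the sets
of frequencies whose lines meet $B$.

If $B$ has centre $(\beta_0,\alpha_0)$ and radius $|t|$, consider the
frame
\begin{equation}\label{eq:dirframe}
 \bigl(x,\ (y-\beta_0x)/t,\ (z-\alpha_0x)/t\bigr).
\end{equation}
It maps $B$ to the unit ball, keeps $s$ and $s'$, and replaces $u$ and
$u'$ by $(u+s\beta_0-\alpha_0)/t$ and $(u'+s'\alpha_0-\beta_0)/t$. In
this frame, $S_B=\{|u|\le1\}$ and $T_B=\{|u'|\le1\}$, and all other
normals of $S$ and $T$ reduce to $x$. This has two consequences.
\begin{enumerate}[label=\textup{(D\arabic*)},leftmargin=*]
\item The lines of $\xi\in S$ and $\eta\in T$ meet in $B$ if and only
if $\xi\in S_B$ and $\eta\in T_B$.
\item The triples $(S_B,T_B,S\setminus S_B)$ and
$(S_B,T_B,T\setminus T_B)$ are transverse.
\end{enumerate}

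\begin{lemma}\label{lem:localize}
For any partition of $\Z_2^2$ into boundedly many cells,
\[
 2^{-p}\norm\Phi_p^p\le
 \sum_{B}\norm{\min(|f_{S_B}|,|g_{T_B}|)}_p^p
 +\sum_{B\setminus B'}\Bigl(\norm{f_{S_B\setminus S_{B'}}}_p^p
      +\norm{g_{T_B\setminus T_{B'}}}_p^p\Bigr)+O(1),
\]
where the sums run over the balls and the annuli of the partition.
\end{lemma}
\begin{proof}
As $B$ ranges over all the balls used to describe the cells, the sets
$S_B$ divide $S$ into atoms, and the sets $T_B$ divide $T$ into atoms.
Let $J=O(1)$ be the total number of atoms. Let $\Theta$ be the maximum
of $\min(|F_1|,|F_2|,|F_3|)$ over all triples of restrictions of $f$ or
$g$ to unions of atoms that are transverse. By \eqref{eq:trilinear},
$\norm\Theta_p=O(1)$.

Consider a point of $\T^3$ at which $\Phi>4J\Theta$. There are atoms
$G\subseteq S$ and $G'\subseteq T$ with $|f_G|,|g_{G'}|>\Theta$ at this
point. Choose a frequency in each, and consider the cell, $B$ or
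$B\setminus B'$, in which their lines meet. By (D1), $G\subseteq S_B$
and $G'\subseteq T_B$. So (D2) gives
\[
 |f-f_{S_B}|\le\Theta,\qquad|g-g_{T_B}|\le\Theta.
\]
If the cell is $B$, it follows that
$\Phi\le2\min(|f_{S_B}|,|g_{T_B}|)$. If it is $B\setminus B'$, then by
(D1) either $G$ misses $S_{B'}$ or $G'$ misses $T_{B'}$. In both cases
(D2) gives $\min(|f_{S_{B'}}|,|g_{T_{B'}}|)\le\Theta$, and so
$\Phi\le2\max(|f_{S_B\setminus S_{B'}}|,|g_{T_B\setminus T_{B'}}|)$.
Integration completes the proof.
\end{proof}

\subsection{Choice of the partition}
\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
The asymptotic directions of $\xi\in S$ that have the form
$(1,\beta,\alpha)$ give at most two \emph{marked points} in
$\overline\Q_2^{\,2}$. They are the solutions of
\begin{equation}\label{eq:marked}
 \alpha=u+s\beta,\qquad z_{xx}+2z_{xy}\beta+z_{yy}\beta^2=0.
\end{equation}
Place mass $|\widehat f(\xi)|^2$ at each marked point of $\xi$. The
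resulting measure $\mu$ has total mass at most two. The frequencies
sharing a marked point form a polar set, so the atoms of $\mu$ are
$o(1)$.

Fix $\delta>0$. Lemma~\ref{lem:cells} gives a partition into at most
$J_\delta$ cells of mass at most $\delta$. Fix $\delta'>0$, and apply
the grouping principle with $\delta'$ to the shells $B\setminus B'$ of
each annulus, using the numbers
$w_f(S_B\setminus S_{B'})+w_g(T_B\setminus T_{B'})$. Split every block
consisting of a single shell into three balls. By \eqref{eq:basic}, the
remaining annuli contribute at most
\begin{equation}\label{eq:annuli}
 2J_\delta(\delta')^{q-1}A^p
\end{equation}
in Lemma~\ref{lem:localize}. The other cells are balls $B$ with
$\mu(\overline B)\le\delta$. Finally, divide each such ball, of radius
$r$, into $\eps^{-6}$ balls $Q$ of radius $\eps^3r$.

Write $S_Q=S_Q'\cup S_Q''$, where $S_Q'$ consists of the frequencies
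with a marked point in $\overline B$, and $S_Q''$ is the rest. Then
\begin{equation}\label{eq:balls}
 \sum_Q\norm{f_{S_Q'}}_p^p
 \le\eps^{-6}A^p\sum_B\mu(\overline B)^q
 \le2\eps^{-6}\delta^{q-1}A^p.
\end{equation}
For $S_Q''$, use the frame \eqref{eq:dirframe} with centre in $Q$ and
$|t|=\eps^2r$. In this frame $|u|,|s|\le\eps$ on $S_Q$, the normals of
$T_Q$ reduce to $y$, and
$\overline B=\{|\beta|,|\alpha|\le\eps^{-2}\}$. Asymptotic directions
do not depend on the frame. So on $S_Q''$ the quadratic in
\eqref{eq:marked} has no root with $|\beta|\le\eps^{-2}$. It is
therefore $z_{xx}(1-\lambda_1\beta)(1-\lambda_2\beta)$, with
$z_{xx}\ne0$ and $|\lambda_1|,|\lambda_2|<\eps^2$. Since
$2\eps^2\le\eps$, this implies \eqref{eq:curved}.
Proposition~\ref{prop:bilinear} gives
\[
 \norm{\min(|f_{S_Q''}|,|g_{T_Q}|)}_p=o(A).
\]
There are boundedly many $Q$. By Lemma~\ref{lem:localize},
\eqref{eq:annuli} and \eqref{eq:balls},
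\[
 \limsup A^{-p}\norm\Phi_p^p
 \le C\bigl(\delta^{q-1}+J_\delta(\delta')^{q-1}\bigr).
\]
Let $\delta'\to0$, and then $\delta\to0$.
\end{proof}

\subsection{The contradiction}
\begin{proof}[Proof of Theorem~\ref{thm:core}]
We show that $\norm f_p=o(A)$ for every admissible $f$, which
contradicts the definition of $A$. After splitting $f$ into three parts
and permuting the standard coordinates, we may assume that $P_z\ne0$
and $(u,s)\in\Z_2^2$ on its spectrum. By \eqref{eq:diffuse}, we may
assume that $f$ is diffuse.

Use Lemma~\ref{lem:cells} to partition the $(u,s)$-square into boundedly
many cells $G$ of weight at most $\delta$. Any two of them are separated
by a ball. In the frame used in \eqref{eq:ballframe}, the reduction of a
normal has a nonzero $z'$-coefficient exactly when $(u,s)$ lies in that
ball. So Proposition~\ref{prop:pairs} applies to every pair
$f_G,f_{G'}$. Since
\[
 |f|\le\max_G|f_G|+\sum_{G\ne G'}\min(|f_G|,|f_{G'}|),
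\]
inequality \eqref{eq:basic} gives
$\norm f_p\le\delta^{1/2-1/p}A+o(A)$. As $\delta$ is arbitrary, the
proof is complete.
\end{proof}

\section{Algebraic reduction and the main theorems}\label{sec:algebra}
It remains to estimate polar sets and to pass from $\Z^3$ to $\Z^d$. We
use B\'ezout's inequality: the degree of an intersection of algebraic
sets is at most the product of their degrees.

\subsection{Curves}
\begin{lemma}\label{lem:curves}
If $Z\subset\C^d$ is an irreducible curve of degree at most $D$ and is
not a line, then $K_4(Z\cap\Z^d)^4\le1+D^2$. Consequently,
Theorem~\ref{thm:refined} holds when $\dim V\le1$.
\end{lemma}
\begin{proof}
If $Z=Z+h$ with $h\ne0$, then $Z$ contains infinitely many points of a
line, and so is that line. Hence $\#(Z\cap(Z+h))\le D^2$ for $h\ne0$.
By the Cauchy--Schwarz inequality,
\[
 \norm f_4^4=\sum_h\Bigl|\sum_\xi\widehat f(\xi+h)
      \overline{\widehat f(\xi)}\Bigr|^2\le(1+D^2)\norm f_2^4.
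\]
The last assertion follows from \eqref{eq:union}.
\end{proof}

\subsection{Surfaces and completion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:refined}]
We may assume that $E$ is finite and nonempty. By \eqref{eq:union} and
Lemma~\ref{lem:curves}, we may also assume that $V$ is an irreducible
surface other than a plane. In particular, $d\ge3$.

First let $d=3$, and write $V=\{P=0\}$ with $P$ irreducible. Expand
$P=\sum c_iP_i$, where the $P_i$ are rational polynomials of degree at
most $\deg P$ and the $c_i$ are linearly independent over $\Q$. Every
$P_i$ vanishes on $E$. If some $P_i$ is not a multiple of $P$, then $E$
lies on a curve in $V$ of degree at most $D^2$, and
Lemma~\ref{lem:curves} applies. So we may assume that $P$ is rational.

Suppose that $\partial_eP$ is the zero polynomial for some rational
$e\ne0$. After a change of coordinates in $GL_3(\Z)$, we have
$V=Z\times\C$, where $Z$ is an irreducible plane curve other than a
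line. Write $f=\sum_{n\in Z\cap\Z^2}f_n(\theta_3)e^{2\pi in\cdot\theta'}$.
Lemma~\ref{lem:curves} in the variable $\theta'$, followed by
Minkowski's inequality, gives $\norm f_p^2\le C\sum_n\norm{f_n}_p^2$.
Each term of $f$ has spectrum on a line in $V$, so \eqref{eq:refined}
follows.

Otherwise, $V\cap\{\partial_eP=0\}$ has dimension at most one and degree
at most $D^2$ for every rational $e\ne0$. By Lemma~\ref{lem:curves},
every polar subset of $E$ satisfies \eqref{eq:refined}. Consider the
polynomials
\[
 \nabla^2P\,(a\times\nabla P,\ b\times\nabla P),
\]
where $a,b$ are standard basis vectors. They do not all vanish on $V$,
since a surface whose second fundamental form vanishes identically is a
plane. One of them thus cuts out in $V$ a set of dimension at most one
and bounded degree, to which Lemma~\ref{lem:curves} applies. The rest
of $E$ satisfies the assumptions of Section~\ref{sec:geometry}.
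Theorem~\ref{thm:core} and \eqref{eq:union} finish the case $d=3$.

Now let $d>3$. We choose a homomorphism $\pi:\Z^d\to\Z^3$ such that
$\pi|_V$ is a finite map, $\pi(V)$ is not a plane, $\pi$ is injective on
$E$, and
\begin{equation}\label{eq:project}
 \tfrac12K_p(S)\le K_p(\pi S)\le2K_p(S)\qquad(S\subseteq E).
\end{equation}
The first three requirements hold on a nonempty Zariski open set of
matrices. For the last, approximate $t^{p/2}$ uniformly on $[0,\#E]$ by
a polynomial. This reduces \eqref{eq:project} to the preservation of
finitely many even moments, which holds as soon as $\pi$ annihilates no
member of a certain finite set of nonzero vectors. Integer matrices are
Zariski dense, so $\pi$ exists.

The surface $\pi(V)$ is irreducible, of degree at most $D$. If
$L\subset\pi(V)$ is a point or a line, then $V\cap\pi^{-1}(L)$ has
dimension at most one and degree at most $D$. The case $d=3$,
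\eqref{eq:project} and Lemma~\ref{lem:curves} now give
\eqref{eq:refined}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under (i), an affine subspace of $V$ contains at most one integer point.
Theorem~\ref{thm:refined} gives (iv), with the stated constant. Under
(iv), H\"older's inequality gives $\norm f_p\le C'\norm f_1$ for
polynomials with spectrum in $E$, where $C'$ depends only on $p$ and
$K_p(E)$. Applying this to the Fej\'er means of $\mu\in M_E(\T^d)$
proves (iii) and the bound on the density. Clearly (iii) implies (ii).

If (i) fails, then $E$ contains a coset $a+\Z h$ with $h\ne0$. Multiply
the Haar measure of the null subgroup $\{\theta:h\cdot\theta=0\}$ by
$e^{2\pi ia\cdot\theta}$. The result is a singular measure with Fourier
transform $\ind_{a+\Z h}$. It equals all its convolution powers, so
(ii) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strichartz}]
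Let $V$ be the graph of $\omega$, and let
$E=\{(n,\omega(n)):n\in\Z^2\setminus N_\omega\}$. An affine subspace of
$V$ contains at most one point of $E$. Apply Theorem~\ref{thm:refined}.
\end{proof}

\end{document}
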